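# Sharp lower bounds for CM class numbers in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kılıçer and Streng determined the quartic CM fields of CM class number one. We bound CM class numbers from below in every dimension $g$. The degree of the field of moduli of any polarized CM abelian variety is $\gg\Delta^{1/(2g)-\varepsilon}$, where $\Delta$ is the discriminant of the centre of its endomorphism ring. This exponent is optimal when $g$ is a power of $2$. Using the recently announced zero-free half-plane for Dedekind zeta functions, we make the bound effective and sharp up to a constant. With the same input we show that the exponent for CM class numbers is optimal only for these $g$, and that over all genera together only finitely many generic CM fields have a given CM class number.

## 1. Introduction

Let $K$ be a CM field of degree $2g$, with maximal real subfield $F$ and absolute discriminant $d_K$. Let $\Phi$ be a primitive CM type, with reflex field $K^r$ and reflex norm $\mathfrak n$. Let $I_0$ be the group of fractional ideals $\mathfrak a$ of $K^r$ such that $\mathfrak n(\mathfrak a)=(x)$ for some $x\in K^\times$ with $x\bar x\in\mathbb Q$. The *CM class number* is $h(K,\Phi)=[I_{K^r}:I_0]$.

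Write $\mathbb Q(A,\lambda)$ for the field of moduli of a polarized abelian variety. If $A$ has type $(K,\Phi)$ and endomorphism ring $\mathcal O_K$, then by [Sh, §15.3]
$$h(K,\Phi)=[K^r\,\mathbb Q(A,\lambda):K^r].\tag{1}$$
We call $K$ a *Weyl* CM field if its Galois closure has the generic group $\{\pm1\}^g\rtimes S_g$. For $g=2$ these are the non-normal quartic CM fields.

### Previous results

- Kılıçer and Streng [KS] proved that for $g=2$ exactly $63$ Weyl fields and $20$ cyclic fields have CM class number one. They deduced that only finitely many simple CM curves of genus $2$ are defined over their reflex field. Kılıçer [Ki] treated sextic fields containing an imaginary quadratic field.
- For Weyl fields of fixed degree, Tsimerman [T1] proved $h(K,\Phi)=(d_K/d_F)^{1/2+o_g(1)}$. This is not uniform in $g$.
- For arbitrary CM types, Tsimerman [T2] proved Edixhoven's conjecture: a CM point of $\mathcal A_g$ has degree $\gg_g\Delta^{\delta_g}$ for some $\delta_g>0$. The exponent is unspecified and comes from the Masser–Wüstholz isogeny theorem.
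- The bounds of [T1, T2] were ineffective because of Siegel zeros. That obstacle was removed in 2026 [O], so effectivity alone, for fixed $g$, is not claimed as new here.

### New results

Some of our results use the following statement.

> **(Q)** There is an absolute $\delta_0>0$ such that no Dedekind zeta function vanishes in $\operatorname{Re}s>1-\delta_0$.

Following [O], Cureton and Thorner [CT, Theorem 1.1] announced this with $\delta_0=1/32$; see also [Li]. These are preprints, so every statement that depends on (Q) is marked. The unmarked statements rest only on refereed results.

**Theorem 1.** *Let $(A,\lambda)$ be a polarized CM abelian variety of dimension $g$ over $\overline{\mathbb Q}$, not necessarily simple. Let $R$ be the centre of $\operatorname{End}A$, of rank $2n\le 2g$, and put $\Delta=|\operatorname{disc}R|$.*

*(a) For every $\varepsilon>0$ we have $[\mathbb Q(A,\lambda):\mathbb Q]\gg_{g,\varepsilon}\Delta^{1/(2n)-\varepsilon}$.*

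*(b) Given (Q), there is an effective $c_g>0$ with $[\mathbb Q(A,\lambda):\mathbb Q]\ge c_g\,\Delta^{1/(2n)}/\log\log\Delta$.*

By (1), every primitive pair therefore satisfies $h(K,\Phi)\gg_{g,\varepsilon}d_K^{1/(2g)-\varepsilon}$ and, given (Q),
$$h(K,\Phi)\gg_g \frac{d_K^{1/(2g)}}{\log\log d_K}.\tag{2}$$
For $g=1$ these are the bounds of Siegel and Littlewood.

**Theorem 2.** *Let $g$ be a power of $2$. There are infinitely many primitive pairs $(K,\Phi)$ of degree $2g$ with $h(K,\Phi)\ll_g d_K^{1/(2g)}\log d_K$. Each is the type of a principally polarized abelian variety with endomorphism ring $\mathcal O_K$. Given (Q), the pairs can be chosen with $h(K,\Phi)\ll_g d_K^{1/(2g)}/\log\log d_K$.*

So for these $g$ the supremum of the admissible exponents in Edixhoven's conjecture is exactly $1/(2g)$, and (2) is sharp up to the constant.

**Theorem 3.** *Given (Q), there is $\eta_g>0$ such that every primitive pair with $[K:\mathbb Q]=2g$, $[K^r:\mathbb Q]=2r$ and $2g\ne2^r$ satisfies*
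$$h(K,\Phi)\gg_g d_K^{1/(2g)+\eta_g}.$$
*Hence the exponent in (2) is optimal if and only if $g$ is a power of $2$.*

**Theorem 4.** *Given (Q), there is an effective absolute constant $c>0$ such that $h(K,\Phi)\ge c\,d_K^{1/50}$ for every Weyl CM field $K$ of every degree.*

Some hypothesis on $K$ is needed in Theorem 4. The curves $y^2=x^p+1$ give primitive pairs of CM class number one for all odd primes $p$.

**Corollary 5.** *Assume (Q) and fix $h\ge1$. Consider the curves over $\overline{\mathbb Q}$ with simple CM Jacobian, with any endomorphism order, whose field of moduli generates an extension of degree at most $h$ of the reflex field.*

*(i) In each genus $g$ there are finitely many. Their endomorphism rings satisfy the effective bound $\Delta\ll_g(h\log\log 3h)^{2g}$.*

*(ii) Over all genera together, only finitely many have a Weyl CM field. Their genera and discriminants are effectively bounded.*

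The finiteness statement of [KS] is the case $g=2$, $h=1$. We do not produce explicit lists of fields for $g\ge3$.

**Conventions.** Implied constants depend only on $g$ unless stated otherwise. They are effective except when they depend on $\varepsilon$. We write $\mathrm N\mathfrak a$ for the absolute norm of an ideal and $h_{\rm Fal}$ for the stable Faltings height.

## 2. Inputs

**The period theorem** (Gaudron–Rémond [GR1, Théorème 1.2]). Let $(B,L)$ be a polarized abelian variety of dimension $n$ over a number field $k$. For $\sigma:k\to\mathbb C$, let $\delta_\sigma$ be the least length of a period of $B_\sigma$ that is not a period of a proper abelian subvariety. Lengths are taken for the Riemann form of $L_\sigma$. Then
$$\sum_\sigma\frac{(\deg_LB)^{1/n}}{\delta_\sigma^2}\le 50\,n^{2n+6}[k:\mathbb Q]\max\bigl(1,h_{\rm Fal}(B),\log\deg_LB\bigr).\tag{3}$$

**Heights.** Let $B$ have CM by $\mathcal O_K$, of any type. Then
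$$h_{\rm Fal}(B)\ll_{g,\varepsilon}d_K^{\varepsilon},\qquad\text{and given (Q),}\quad h_{\rm Fal}(B)\ll\log d_K.\tag{4}$$
The first bound is [T2, Corollary 3.3]. The second follows from the same argument, which we recall.

Let $\chi$ be the character of $K/F$. By the averaged Colmez formula [AGHM, YZ], the mean of the heights over the $2^g$ types is
$$-\tfrac12\tfrac{L'}{L}(0,\chi)-\tfrac14\log(d_K/d_F)+O(1).$$
Each height is bounded below in terms of $g$ by Bost's inequality. The functional equation then gives $h_{\rm Fal}(B)\ll|\frac{L'}{L}(1,\chi)|+\log d_K$. Finally,
$$\tfrac{L'}{L}(1,\chi)=\sum_{|\operatorname{Im}\rho|\le1}(1-\rho)^{-1}+O(\log d_K),$$
where the sum is over $O(\log d_K)$ nontrivial zeros [LO, §5]. Under (Q) each term is $O(1)$.

**Primes.** Assume (Q). Every finite-order Hecke $L$-function is a factor of a Dedekind zeta function, so it has the same zero-free half-plane. Let $\chi$ be a ray class character modulo $\mathfrak f$ of a number field $M$, and put $Q=3d_M\mathrm N\mathfrak f$. Let $\delta_\chi$ be $1$ if $\chi$ is trivial and $0$ otherwise.

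The truncated explicit formula [LO, §§5–9], with Minkowski's bound $[M:\mathbb Q]=O(\log Q)$, gives an absolute $\theta\in(\frac12,1)$ such that
$$\sum_{\mathrm N\mathfrak p\le x}\chi(\mathfrak p)=\delta_\chi\operatorname{Li}(x)+O(x^\theta\log Q)\qquad(x\ge2).\tag{5}$$
(See [FSW] for the Chebotarev form.) By partial summation,
$$\sum_{y<\mathrm N\mathfrak p\le z}\frac{\chi(\mathfrak p)}{\mathrm N\mathfrak p}=\delta_\chi\log\frac{\log z}{\log y}+O(y^{\theta-1}\log Q)\qquad(2\le y\le z).\tag{6}$$
The constants in (5) and (6) are absolute.

## 3. The basic inequality and Theorem 1(a)

Bounding endomorphism rings by means of a period theorem goes back to Masser and Wüstholz and is developed in [GR2]. We apply (3) to the abelian variety whose period lattice is $R$ itself, using many conjugates at once.

### 3.1. An auxiliary abelian variety

Let $A$ be isogenous to $\prod A_i^{m_i}$, with the $A_i$ simple, pairwise non-isogenous and of types $(K_i,\Phi_i)$. Then $E=R\otimes\mathbb Q=\prod K_i$. Put $\Sigma=\operatorname{Hom}(E,\mathbb C)$ and $\Phi=\bigsqcup\Phi_i$, and identify $E\otimes\mathbb R$ with $\mathbb C^\Phi$. Define
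$$B=\mathbb C^\Phi/R .$$
This variety is isogenous to $\prod A_i$, so $\operatorname{End}^0B=E$. Every abelian subvariety of $B$ is the image of an endomorphism. Hence *a period lying in $E^\times$ is not a period of a proper abelian subvariety*. The same holds for $\mathbb C^\Phi/\Lambda$ with any lattice $\Lambda\subset E$.

Let $\omega_1,\dots,\omega_{2g}$ be a basis of $H_1(A,\mathbb Z)$. The map $x\mapsto(x\omega_1,\dots,x\omega_{2g})$ from $\mathbb C^\Phi$ to $\operatorname{Lie}A^{2g}$ is injective and complex linear. The preimage of the period lattice is exactly $R$. Thus $B$ is an abelian subvariety of $A^{2g}$.

Put $D=[\mathbb Q(A,\lambda):\mathbb Q]$. A level $3$ structure rigidifies $(A,\lambda)$, so $(A,\lambda)$ has a model with rational $3$-torsion over a field $k\subset\mathbb C$ with $[k:\mathbb Q]\ll D$. All endomorphisms of an abelian variety are defined over its $3$-torsion field [Si, Theorem 2.4]. So $B$, which is the image of an endomorphism of $A^{2g}$, is defined over $k$, and so are its endomorphisms. Every polarization of $B$ differs from the one induced by $\lambda$ by an element of $E$, so it too is defined over $k$.

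### 3.2. Reflex norms

Let $\widetilde E\subset\mathbb C$ be the compositum of the fields $\varphi(E)$ for $\varphi\in\Sigma$, and let $G=\operatorname{Gal}(\widetilde E/\mathbb Q)$. Let $M$ be the reflex field, that is, the fixed field of the stabilizer of $\Phi$. Then $[M:\mathbb Q]\le2^n$ and $\log d_M\ll\log\Delta$. We enlarge $k$ to contain $M$.

*The translates $\tau\Phi$, for $\tau\in G$, separate the points of $\Sigma$.* Indeed, their indicator functions generate $E'\otimes\mathbb C$ for a subalgebra $E'\subset E$, and $E'\otimes\mathbb C$ contains the complex structure. So every $E'$-linear endomorphism of $E$ lies in $\operatorname{End}^0B=E$. This forces $E'=E$.

The reflex norm is characterized by $\varphi(\mathfrak n(\mathfrak a))=\prod\sigma(\mathfrak a)$, the product being over the embeddings $\sigma:M\to\widetilde E$ with $\varphi\in\sigma\Phi$. It satisfies $\mathfrak n(\mathfrak a)\overline{\mathfrak n(\mathfrak a)}=\mathrm N\mathfrak a\cdot\mathcal O_E$.

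Call a prime $\mathfrak p$ of $M$ *good* if its norm is a prime number not dividing $\Delta$. Let $\mathfrak P$ be a prime of $\widetilde E$ above a good $\mathfrak p$. Then $\mathfrak P$ divides $\sigma(\mathfrak p)$ only when $\sigma$ is the inclusion. Therefore
$$\operatorname{ord}_{\tau\mathfrak P}\varphi(\mathfrak n(\mathfrak p))=1_{\tau\Phi}(\varphi)\qquad(\tau\in G,\ \varphi\in\Sigma).\tag{7}$$

Call an integral ideal $\mathfrak a$ of $M$ *admissible* if it is a product of good primes with distinct norms. Let $\Lambda_{\mathfrak a}\subset E$ be the lattice that equals $\mathfrak n(\mathfrak a)^{-1}$ at the primes dividing $\mathrm N\mathfrak a$ and equals $R$ at all other primes. Then
$$\mathrm N\mathfrak a\cdot\Lambda_{\mathfrak a}\subset R\subset\Lambda_{\mathfrak a}.$$
Call admissible $\mathfrak a$ and $\mathfrak b$ *equivalent* if some $x\in E^\times$ satisfies
$$x\Lambda_{\mathfrak a}=\Lambda_{\mathfrak b},\qquad x\bar x=\mathrm N\mathfrak a/\mathrm N\mathfrak b.\tag{8}$$

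### 3.3. The inequality

Put $\mathcal H=\max(h_{\rm Fal}(B),\log\Delta)$. The isogeny $B\to\mathbb C^\Phi/\mathcal O_E$ has degree at most $\Delta^{1/2}$, so it changes the height by $O(\log\Delta)$. By (4),
$$\mathcal H\ll_{g,\varepsilon}\Delta^\varepsilon,\qquad\text{and given (Q),}\quad\mathcal H\ll\log\Delta.\tag{9}$$

**Proposition 6.** *Choose weights $w_\varphi\in[1,\Delta]$ for $\varphi\in\Phi$. Let $\mathcal S$ be a set of pairwise inequivalent admissible ideals, and choose $\omega_{\mathfrak a}\in\Lambda_{\mathfrak a}\cap E^\times$ for each $\mathfrak a\in\mathcal S$. Then*
$$D\,\mathcal H\gg\Delta^{1/(2n)}\Bigl(\prod_\varphi w_\varphi\Bigr)^{1/n}\sum_{\mathfrak a\in\mathcal S}\frac1{\mathrm N\mathfrak a\,\max_\varphi w_\varphi|\varphi(\omega_{\mathfrak a})|^2}.$$

*Proof.* We first choose a polarization. The lattice $\mathcal O_E\subset\mathbb C^\Phi$ has covolume at most $\Delta^{1/2}$, and its nonzero vectors have length at least $1$. By Minkowski's second theorem it contains a $\mathbb Q$-basis $b_j$ of $E$ with all lengths $\ll\Delta^{1/2}$.

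The elements $b_j-\bar b_j$ span $(i\mathbb R)^\Phi$. So for $T_0$ a suitable constant multiple of $\Delta^{1/2}$, there is $\zeta\in2\mathcal O_E$ with
$$\varphi(\zeta)=i\xi_\varphi,\qquad T_0w_\varphi\le\xi_\varphi\le3T_0w_\varphi\qquad(\varphi\in\Phi).$$
The Hermitian form $H(z,z')=2\sum_\varphi\xi_\varphi\bar z_\varphi z'_\varphi$ is positive definite. On $R$ its imaginary part is $-\operatorname{Tr}_{E/\mathbb Q}(\zeta\bar zz')\in2\mathbb Z$. So $H$ is twice a polarization, and hence is the Riemann form of an ample line bundle $L$ defined over $k$. The degree is $n!$ times the covolume of $R$ for $H$:
$$\deg_LB=n!\,\Delta^{1/2}\prod_\varphi\xi_\varphi .$$
In particular $\log\deg_LB\ll\log\Delta$.

Now let $\mathfrak a$ be admissible. Apply the main theorem of complex multiplication for CM algebras [Sh, §18] to an idele of $M$ with ideal $\mathfrak a$ and with component $1$ outside $\mathfrak a$. It gives $\sigma_{\mathfrak a}\in\operatorname{Aut}(\mathbb C/M)$ and an $E$-linear isomorphism
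$$(B,L)^{\sigma_{\mathfrak a}}\cong(\mathbb C^\Phi/\Lambda_{\mathfrak a},\ \mathrm N\mathfrak a\cdot H)$$
of polarized varieties. If $\sigma_{\mathfrak a}$ and $\sigma_{\mathfrak b}$ agree on $k$, comparing the two uniformizations gives an $x$ as in (8). So the ideals in $\mathcal S$ give distinct embeddings of $k$. For each of them,
$$\delta_{\sigma_{\mathfrak a}}^2\le\mathrm N\mathfrak a\cdot H(\omega_{\mathfrak a},\omega_{\mathfrak a})\le6nT_0\,\mathrm N\mathfrak a\,\max_\varphi w_\varphi|\varphi(\omega_{\mathfrak a})|^2 .$$
Insert this in (3). The factor $T_0$ cancels. ∎

*Proof of Theorem 1(a).* Take $\mathcal S=\{\mathcal O_M\}$, $\omega_{\mathcal O_M}=1$ and all $w_\varphi=1$. This gives $D\mathcal H\gg\Delta^{1/(2n)}$. Now apply (9). ∎

## 4. Proof of Theorem 1(b)

If the small admissible ideals are pairwise inequivalent, we sum over them in Proposition 6. If two of them are equivalent, we obtain a subalgebra of small discriminant, and this supplies even shorter periods.

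**Lemma 7.** *Let $\mathfrak a\ne\mathfrak b$ be equivalent admissible ideals of norm at most $Y$, with $x$ as in (8). Put $\alpha=\mathrm N\mathfrak b\cdot x$, $E_1=\mathbb Q[\alpha]$ and $\Delta_1=|\operatorname{disc}\mathbb Z[\alpha]|$. Then $\alpha\in R$ and $\Delta_1\le(2Y)^{4n^2}$. Moreover:*

*(i) if $\mathrm N\mathfrak a\ne\mathrm N\mathfrak b$, then $\Delta\le\Delta_1$;*

*(ii) some fibre of the restriction map $\Sigma\to\operatorname{Hom}(E_1,\mathbb C)$ is contained in $\Phi$.*

*Proof.* Since $1\in\Lambda_{\mathfrak a}$, we have $\alpha\in\mathrm N\mathfrak b\cdot\Lambda_{\mathfrak b}\subset R$. All conjugates of $\alpha$ have absolute value $(\mathrm N\mathfrak a\,\mathrm N\mathfrak b)^{1/2}\le Y$, which bounds $\Delta_1$. Also $x\mathcal O_E=\mathfrak n(\mathfrak a)\mathfrak n(\mathfrak b)^{-1}$.

(i) Take a prime $p$ dividing exactly one of the two norms. By (7), for a suitable $\mathfrak P\mid p$ and a fixed sign we have $\operatorname{ord}_{\tau\mathfrak P}\varphi(x)=\pm1_{\tau\Phi}(\varphi)$ for all $\tau$ and $\varphi$. The translates of $\Phi$ separate points, so the numbers $\varphi(x)$ are distinct. Hence $\mathbb Z[\alpha]$ has finite index in $R$.

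(ii) Since $E_1=\mathbb Q[x]=\mathbb Q[x^{-1}]$, we may assume by symmetry that some prime $\mathfrak p$ divides $\mathfrak a$ but not $\mathfrak b$. Let $\mathfrak P\mid\mathfrak p$. By (7),
$$\operatorname{ord}_{\mathfrak P}\varphi(x)=1_\Phi(\varphi)-1_{\Phi'}(\varphi).$$
Here $\Phi'=\emptyset$ if $\mathrm N\mathfrak p\nmid\mathrm N\mathfrak b$. Otherwise $\Phi'=\tau\Phi$, where $\tau^{-1}\mathfrak P$ divides $\mathfrak b$. In that case $\tau$ is not the identity on $M$, so $\Phi'\ne\Phi$.

Thus some $\varphi$ has $\operatorname{ord}_{\mathfrak P}\varphi(x)=1$. Every $\varphi'$ in the same fibre has $\varphi'(x)=\varphi(x)$, and hence lies in $\Phi$. ∎

Assume (Q). We may suppose that $\Delta$ is large in terms of $g$. Put
$$X=\Delta^{1/(9n^2)},\qquad X_1=X^{1/(13n^4)}.$$
The primes of $M$ of norm greater than $y$ that are not good contribute $O(y^{-1/2}+y^{-1}\log\Delta)$ to $\sum1/\mathrm N\mathfrak p$. So (6) gives
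$$\sum_{\substack{y<\mathrm N\mathfrak p\le z\\ \mathfrak p\text{ good}}}\frac1{\mathrm N\mathfrak p}=\log\frac{\log z}{\log y}+O(y^{\theta-1}\log\Delta).\tag{10}$$

**Case 1: the admissible ideals of norm at most $X_1$ are pairwise inequivalent.**

Let $a(p)\le2^n$ be the number of good primes of norm $p$, and put $z=X_1^{1/2^{n+2}}$. Give mass $1/\mathrm N\mathfrak a$ to each admissible ideal whose prime factors have norm at most $z$. By (10) with $y=(\log\Delta)^{1/(1-\theta)}$, the total mass is
$$\prod_{p\le z}\Bigl(1+\frac{a(p)}p\Bigr)\gg\frac{\log\Delta}{\log\log\Delta}.$$
The mean value of $\log\mathrm N\mathfrak a$ for this measure is
$$\sum_{p\le z}\frac{a(p)\log p}{p+a(p)}\le2^{n+1}\log z=\tfrac12\log X_1 .$$
By Markov's inequality, at least half the mass lies on ideals of norm at most $X_1$. Apply Proposition 6 to these ideals, with $\omega_{\mathfrak a}=1$ and $w_\varphi=1$. By (9),
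$$D\log\Delta\gg\Delta^{1/(2n)}\frac{\log\Delta}{\log\log\Delta},$$
which is the required bound.

**Case 2: two distinct admissible ideals of norm at most $X_1$ are equivalent.**

Take $E_1=\prod_jE_{1,j}$ and $\Delta_1\le(2X_1)^{4n^2}$ from Lemma 7, where the $E_{1,j}$ are fields. Note that $\Delta_1\mathcal O_{E_1}\subset\mathbb Z[\alpha]\subset R$.

Let $\Psi\subset\operatorname{Hom}(E_1,\mathbb C)$ consist of the homomorphisms whose whole fibre lies in $\Phi$. It is nonempty by Lemma 7(ii). Let $\beta_j\in[0,1]$ be the proportion of the embeddings of $E_{1,j}$ that lie in $\Psi$. Put $\beta_\varphi=\beta_j$ when $\varphi|_{E_1}$ factors through $E_{1,j}$. Then $\beta_\varphi\ge1/(2n)$ for at least one $\varphi\in\Phi$.

Let $\mathfrak p$ be a good prime of norm $p$, and let $\mathfrak P\mid\mathfrak p$. The decomposition group of $\mathfrak P$ fixes $M$, so it stabilizes $\Phi$ and $\Psi$. Hence there is an ideal $\mathfrak c=\prod_j\mathfrak c_j$ of $\mathcal O_{E_1}$, supported above $p$, with $\operatorname{ord}_{\mathfrak P}\psi(\mathfrak c)=1_\Psi(\psi)$ for all $\psi$. It satisfies $\mathrm N\mathfrak c_j=p^{\beta_j[E_{1,j}:\mathbb Q]}$.

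By (7), $\mathfrak c\mathcal O_E$ divides $\mathfrak n(\mathfrak p)$. Checking prime by prime, we get $\Delta_1\mathfrak c^{-1}\subset\Lambda_{\mathfrak p}$. By Minkowski's theorem, each $\mathfrak c_j^{-1}$ contains a nonzero element whose conjugates all have absolute value at most $\Delta_1^{1/2}p^{-\beta_j}$. Combining these elements and multiplying by $\Delta_1$ gives $\omega_{\mathfrak p}\in\Lambda_{\mathfrak p}\cap E^\times$ with
$$|\varphi(\omega_{\mathfrak p})|\le\Delta_1^{3/2}p^{-\beta_\varphi}\qquad(\varphi\in\Phi).$$

Let $\mathcal S$ contain one good prime of each norm occurring in $(X,X^2]$. These primes are pairwise inequivalent by Lemma 7(i), because $(2X^2)^{4n^2}<\Delta$. By (10), $\sum_{\mathfrak p\in\mathcal S}1/\mathrm N\mathfrak p\gg1$.

Take $w_\varphi=X^{2\beta_\varphi}$. Then $w_\varphi|\varphi(\omega_{\mathfrak p})|^2\le\Delta_1^3$ and $(\prod w_\varphi)^{1/n}\ge X^{1/n^2}$. Proposition 6 and (9) give
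$$D\log\Delta\gg\Delta^{1/(2n)}X^{1/n^2}\Delta_1^{-3}\gg\Delta^{1/(2n)}X^{1/(13n^2)} .$$
This is stronger than required. ∎

## 5. Proof of Theorem 2

Write $g=2^{r-1}$. Fix a totally real field $F_0$ of degree $r$ and an odd prime $\ell$ unramified in $F_0$. Let $\alpha\in\mathcal O_{F_0}$ be totally positive, with norm a prime $q\nmid2\ell d_{F_0}$. Infinitely many $q$ occur, since the trivial narrow ideal class contains infinitely many primes of degree one. Put $K_0=F_0(\sqrt{-\ell\alpha})$, and let $\chi$ be the character of $K_0/F_0$.

Let $\alpha_1,\dots,\alpha_r$ be the conjugates of $\alpha$. Their product is $q$. So each prime above $q$ in the Galois closure of $F_0$ divides exactly one $\alpha_i$, and divides it exactly once.

In the Galois closure of $K_0$, an inertia group at $q$ is therefore generated by the sign change of a single $\sqrt{-\ell\alpha_i}$, and every $i$ occurs. Hence all $2^r$ CM types of $K_0$ are conjugate. They separate the embeddings of $K_0$, so they are primitive.

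Let $(K,\Phi)$ be the reflex of one of these types. It is primitive of degree $2^r=2g$, and its reflex field is $K_0$. The embeddings of $K$ correspond to the CM types of $K_0$. Inertia at $q$ acts on these as a product of $g$ disjoint transpositions, so $\operatorname{ord}_qd_K=g$. All other ramified primes divide $2\ell d_{F_0}$. Thus $d_K\asymp q^g$, while $d_{K_0}\asymp q$.

The group $I_0$ contains the principal ideals, so the class number formula gives
$$h(K,\Phi)\le h_{K_0}\ll q^{1/2}L(1,\chi)\ll d_K^{1/(2g)}L(1,\chi).\tag{11}$$
The first bound of the theorem follows from $L(1,\chi)\ll\log q$.

**A principal polarization.** Inertia at $\ell$ is generated by complex conjugation, so $K/F$ is ramified at a finite prime. By class field theory, the norm maps the class group of $K$ onto the narrow class group of $F$.

Choose a totally imaginary $\zeta_0\in K$ with $\operatorname{Im}\varphi(\zeta_0)>0$ for all $\varphi\in\Phi$. The different of $K/F$ is generated by the elements $x-\bar x$ with $x\in\mathcal O_K$. So $\zeta_0\mathfrak D_{K/\mathbb Q}$ is extended from $F$. Hence $\zeta_0\mathfrak D_{K/\mathbb Q}\,\mathfrak b\bar{\mathfrak b}=(\beta)$ for some ideal $\mathfrak b$ of $K$ and some totally positive $\beta\in F$. Then $\zeta_0/\beta$ defines a principal polarization on $\mathbb C^\Phi/\mathfrak b$.

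**The sharper bound.** Assume (Q). We adapt Chowla's construction of small $L$-values. For large $y$, let $\mathfrak m$ be the product of the primes $\mathfrak p\nmid2\ell$ of $F_0$ with norm at most $y$. Choose a totally positive $\alpha_0\in\mathcal O_{F_0}$ such that $-\ell\alpha_0$ is a non-square modulo every $\mathfrak p\mid\mathfrak m$.

The narrow ray class group modulo $\mathfrak m$ has order $e^{O(y)}$. By (5) and orthogonality of characters, for a large constant $C$ the class of $(\alpha_0)$ contains a prime ideal of prime norm $q\in(e^{Cy},2e^{Cy}]$. This ideal has a totally positive generator $\alpha\equiv\alpha_0\pmod{\mathfrak m}$.

For this $\alpha$ we have $\chi(\mathfrak p)=-1$ for all $\mathfrak p\mid\mathfrak m$. By Mertens' theorem for $F_0$, the primes of norm at most $y$ contribute $-\log\log y+O(1)$ to $\log L(1,\chi)$, and those with norm in $(y,y^{1/(1-\theta)}]$ contribute $O(1)$. The remaining primes contribute $O(1)$ by (6). Hence
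$$L(1,\chi)\ll1/\log y\ll1/\log\log d_K,$$
and (11) completes the proof. ∎

## 6. Proof of Theorem 3

Assume (Q). We use the notation of §3.2 with $E=K$, $R=\mathcal O_K$ and $M=K^r$.

A small CM class number will force many short vectors in one ideal, and an interpolation determinant will show that these cannot exist. The use of small split primes is familiar from [EV] and [T1]. The determinant is in the style of Bombieri–Pila and Heath-Brown, and Lemma 9 is the Kempf–Ness argument.

### 6.1. The torus

Embed $K$ in $\mathbb C^\Sigma$. Let $T\subset(\mathbb C^\times)^\Sigma$ be the Mumford–Tate torus, generated by the cocharacters $1_\Psi$ for $\Psi\in G\Phi$. It has the following properties.

- It contains the scalars and is stable under the permutation action of $G$.
- The product $z_\varphi z_{\bar\varphi}$ is independent of $\varphi$ on $T$. So $v\bar v\in\mathbb Q$ for $v\in K\cap T$.
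- The coordinates $z_\varphi$ define pairwise distinct characters $[\varphi]$ of $T$.

The closure $\overline T\subset\mathbb C^\Sigma$ is a cone. Fix $m\ge1$ such that it is the zero set of forms of degree $m$. Put
$$U=\operatorname{span}\{t^{\otimes m}:t\in T\}\subset\operatorname{Sym}^m\mathbb C^\Sigma,\qquad u=\dim U .$$
Then $\overline T=\{z:z^{\otimes m}\in U\}$. The dual $U^*$ is the space of forms of degree $m$ restricted to $T$. It has as a basis the distinct characters $\chi_1,\dots,\chi_u$ given by the monomials of degree $m$. For given $g$ there are only finitely many possibilities for all these data.

**Lemma 8.** *Suppose that a non-diagonal matrix $Z$ has $Zz$ tangent to $T$ at $z$ for all $z\in T$. Then $2g=2^r$.*

*Proof.* The matrices with this tangency property form a vector space stable under conjugation by $T$. So we may assume that $Z\neq0$ is a weight vector of nonzero weight. There are then a character $\alpha\ne0$ and numbers $\rho_\varphi$ such that $(Zz)_\varphi=\rho_\varphi z_{\varphi'}$ when $[\varphi']=[\varphi]+\alpha$. If no such $\varphi'$ exists, then $(Zz)_\varphi=0$ and we put $\rho_\varphi=0$.

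Taking $z=1$ shows that $0\ne\rho\in\operatorname{Lie}T$. Hence $\rho_\varphi+\rho_{\bar\varphi}=c$ is independent of $\varphi$.

The character $\alpha$ is a nonzero difference $[\varphi']-[\varphi]$, so some $\Psi\in G\Phi$ has $\langle\alpha,1_\Psi\rangle=1$. Take any such $\Psi$. For $\varphi\in\Psi$, the character $[\varphi]+\alpha$ pairs to $2$ with $1_\Psi$, so it is not a coordinate. Thus $\rho=0$ on $\Psi$, and hence $\rho=c\ne0$ on $\overline\Psi$.

It follows that $\Psi$ is unique, being the zero set of $\rho$. So $\alpha$ pairs to zero with every translate of $\Phi$ other than $\Psi$ and $\overline\Psi$. It also follows that translation by $\alpha$ is a bijection from $\overline\Psi$ to $\Psi$.

The $r$ conjugate pairs of translates of $\Phi$ define an injection $\Sigma\to\{0,1\}^r$. We have shown that its image is stable under flipping one coordinate. Since $G$ permutes the pairs transitively, the image is stable under all flips. So it is all of $\{0,1\}^r$. ∎

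From now on suppose $2g\ne2^r$.

**Lemma 9.** *Let $l_1,\dots,l_{2g}$ be an orthogonal basis of linear forms on $\mathbb C^\Sigma$, with real weights $a_1,\dots,a_{2g}$. Suppose that the matrix $Z$ defined by $l_i\circ Z=a_il_i$ is not diagonal. Then $U^*$ has a basis consisting of monomials of degree $m$ in the $l_i$ whose total weight exceeds $\frac{mu}{2g}\sum a_i$.*

*Proof.* Let $\Omega$ be a unit vector spanning $\bigwedge^uU$, and let matrices act on $\bigwedge^u\operatorname{Sym}^m\mathbb C^\Sigma$ as derivations. The linear functional $Y\mapsto\langle Y\Omega,\Omega\rangle$ is invariant under conjugation by $G$ and by the maximal compact subgroup of $T$.

These two groups together act irreducibly on $\mathbb C^\Sigma$, since the $[\varphi]$ are distinct and $G$ is transitive on $\Sigma$. By Schur's lemma the functional is a multiple of the trace. Evaluating at the identity gives
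$$\langle Z\Omega,\Omega\rangle=\frac{mu}{2g}\sum a_i .$$
The matrix $Z$ is Hermitian, so the left side is a weighted mean of the eigenvalues of $Z$ occurring in $\Omega$. These eigenvalues are exactly the total weights of the monomial bases of $U^*$.

If none exceeds the mean, then $\Omega$ is an eigenvector. In that case $\exp(tZ)$ preserves $U$, and hence $\overline T$. This contradicts Lemma 8. ∎

### 6.2. The determinant

**Lemma 10.** *There are $c_1,\eta>0$, depending only on $g$, with the following property. Let $\mathfrak a$ be a product of integer powers of good primes. Suppose $v_1,\dots,v_u\in T\cap\mathfrak n(\mathfrak a)^{-1}$ satisfy $\mathrm N\mathfrak a\cdot v_j\bar v_j\le Y$, and the $v_j^{\otimes m}$ span $U$. Then $Y\ge c_1d_K^{(1+\eta)/(2g)}$.*

*Proof.* Let $\mathcal D=\det(\chi_i(v_j))\ne0$ and $\mathcal N=\mathcal D^2(\mathrm N\mathfrak a)^{mu}$. The group $G$ permutes the $\chi_i$, so $\mathcal N\in\mathbb Q$. Also $|\mathcal N|\le u!^2\,Y^{mu}$.

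We claim that $\mathcal N\in\mathbb Z$. Let $\mathfrak P$ be a prime of the Galois closure. By (7), $\mu_\varphi=\operatorname{ord}_{\mathfrak P}\varphi(\mathfrak n(\mathfrak a))$ defines a cocharacter $\mu$ of $T$, with $\mu_\varphi+\mu_{\bar\varphi}=\operatorname{ord}_{\mathfrak P}\mathrm N\mathfrak a$. Complex conjugation permutes the $\chi_i$, so
$$\operatorname{ord}_{\mathfrak P}\mathcal D\ge-\sum_i\langle\chi_i,\mu\rangle=-\frac{mu}2\operatorname{ord}_{\mathfrak P}\mathrm N\mathfrak a .$$
This proves the claim.

Now let $p\mid d_K$ be larger than a constant $p_0(g)$, so that $p$ is tamely ramified. Fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ and normalize $\operatorname{ord}_pp=1$. Over $\mathbb Q_p^{\rm ur}$ the Galois closure of $K$ generates $\mathbb Q_p^{\rm ur}(\varpi)$, where $\varpi^e=p$. Let $\tau$ generate inertia, and write $\tau\varpi=\zeta\varpi$.

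For each cycle of $\tau$ on $\Sigma$, choose $\varphi$ in the cycle and let $f$ be its length. For $0\le b<f$ define
$$l(z)=\sum_{i=0}^{f-1}\zeta^{-ibe/f}z_{\tau^i\varphi},\qquad\text{with weight }b/f .$$
These forms are an orthogonal basis. Their weights sum to $\sum_{\rm cycles}(f-1)/2=\frac12\operatorname{ord}_pd_K$. Some cycle has $f\ge2$, so the associated matrix $Z$ is not diagonal.

Each $v_j$ is $p$-integral, and $\tau\,l(v_j)=\zeta^{be/f}\,l(v_j)$. So $l(v_j)$ is an integral element of $\mathbb Q_p^{\rm ur}\varpi^{be/f}$, and therefore $\operatorname{ord}_pl(v_j)\ge b/f$.

Take the monomial basis of $U^*$ given by Lemma 9. Only finitely many configurations occur for given $g$. So its total weight is at least $(1+\eta)\frac{mu}{4g}\operatorname{ord}_pd_K$ for some $\eta=\eta(g)>0$. For the same reason, the determinant of the change of basis from the $\chi_i$ is a $p$-adic unit if $p_0$ is large enough. Computing $\mathcal D$ in the new basis gives
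$$\operatorname{ord}_p\mathcal N\ge(1+\eta)\frac{mu}{2g}\operatorname{ord}_pd_K .$$
The primes $p\le p_0$ contribute a bounded factor to $d_K$. Hence $|\mathcal N|\gg d_K^{(1+\eta)mu/(2g)}$, and the lemma follows. ∎

### 6.3. Producing the vectors

We need the standard fact that *a subgraph of the grid $\mathbb Z^s$ with $n$ vertices has at most $n\log_2n$ edges*. To prove it, cut the graph by a hyperplane perpendicular to a coordinate axis into nonempty parts of sizes $n_1\le n_2$. At most $n_1$ edges cross, and $n_1\log_2n_1+n_2\log_2n_2+n_1\le n\log_2n$. Now use induction.

We may assume that $d_K$ is large and that $h(K,\Phi)\le d_K$. Put $P=d_K^\kappa$, where $\kappa=\kappa(g)>0$ is small. By (5) there are good primes $\mathfrak p_1,\dots,\mathfrak p_s$ with distinct norms at most $P$, where $s\gg P/\log P$.

For $a\in\mathbb Z^s$ put $\mathfrak p^a=\prod\mathfrak p_i^{a_i}$. Let $\Gamma\subset\mathbb Z^s$ be the subgroup of those $\gamma$ for which $\mathfrak n(\mathfrak p^\gamma)$ has a generator $x_\gamma\in K\cap T$. Put $I=[\mathbb Z^s:\Gamma]$.

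**The index satisfies $I\ll h(K,\Phi)$.** The subgroup $\Gamma_0=\{a:\mathfrak p^a\in I_0\}$ has index at most $h(K,\Phi)$. It is free, so we can choose generators $x_a$ of $\mathfrak n(\mathfrak p^a)$ with $x_a\bar x_a\in\mathbb Q$, multiplicatively in $a\in\Gamma_0$.

Let $\psi$ be a character of $(\mathbb C^\times)^\Sigma$ that is trivial on $T$. By (7), $\psi(x_a)$ is a unit. All its conjugates have absolute value $1$, because $\psi$ is trivial on scalars. So $\psi(x_a)$ is a root of unity in a field of bounded degree. These characters form a group of rank at most $2g$, and they cut out $T$. Thus $x_a\in T$ on a subgroup of bounded index in $\Gamma_0$.

**Spans of short vectors.** For $j\ge0$ and $a\in\mathbb Z^s$, define
$$W_j(a)=\operatorname{span}\{v^{\otimes m}:v\in T\cap\mathfrak n(\mathfrak p^a)^{-1},\ \mathrm N\mathfrak p^a\cdot v\bar v\le P^j\}\subset U .$$
Then $W_0(0)\ne0$. For the standard basis vectors $e_i$ and for $\gamma\in\Gamma$ we have
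$$W_j(a)\subset W_{j+1}(a),\qquad W_j(a)\subset W_{j+1}(a+e_i),\qquad W_j(a+\gamma)=x_\gamma^{-1}W_j(a).$$
So the sets $S_{j,\nu}=\{a\in\mathbb Z^s/\Gamma:\dim W_j(a)\ge\nu\}$ are well defined.

If $\gamma\ne0$, then $x_\gamma$ generates a Zariski dense subgroup of $T$. Indeed, choose $i$ with $\gamma_i\ne0$ and take valuations above $\mathrm N\mathfrak p_i$. By (7), any character trivial on $x_\gamma$ pairs to zero with every $1_{\tau\Phi}$, so it is trivial on $T$. It follows that
$$\gamma\in\Gamma\setminus\{0\}\ \text{ and }\ 0\ne W_j(a)=W_j(a+\gamma)\quad\Longrightarrow\quad W_j(a)=U,\tag{12}$$
because such a space is $T$-stable and contains some $v^{\otimes m}$ with $v\in T$.

Let $J$ be the largest integer with $P^J<c_1d_K^{(1+\eta)/(2g)}$. By Lemma 10, $W_j(a)\ne U$ for all $a$ and all $j\le J$. Put $V=s/(4\log_2(2I))$. For large $d_K$ we have $V\ge P^{1-\kappa}$.

**Claim.** *For $j<J$ and $\nu\ge1$, either $|S_{j+1,\nu+1}|\ge\frac12|S_{j,\nu}|$ or $|S_{j+1,\nu}|\ge V|S_{j,\nu}|$.*

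*Proof.* There are $s|S_{j,\nu}|$ pairs $(a,i)$ with $a\in S_{j,\nu}$, and each has $a+e_i\in S_{j+1,\nu}$. If at least half of them have $a+e_i\in S_{j+1,\nu+1}$, the first alternative holds, since each class arises from at most $s$ pairs.

Otherwise at least half of them have $W_j(a)=W_{j+1}(a+e_i)$. Use these pairs as the edges of a bipartite multigraph on $S_{j,\nu}\sqcup S_{j+1,\nu}$. A closed walk based at $a\in S_{j,\nu}$ lifts to a walk in $\mathbb Z^s$ from $a$ to some $a+\gamma$ with $\gamma\in\Gamma$. The subspace is constant along this walk, so $\gamma=0$ by (12).

Thus each connected component lifts to $\mathbb Z^s$. The lifts of its two sides have different coordinate sums, so the component is isomorphic to a subgraph of the grid. The whole graph has at most $2|S_{j+1,\nu}|\le2I$ vertices. Hence
$$\tfrac12s|S_{j,\nu}|\le2|S_{j+1,\nu}|\log_2(2I),$$
which is the second alternative. ∎

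Apply the claim $J$ times, starting from $S_{0,1}\ne\emptyset$. The first alternative raises $\nu$, so it is used fewer than $u$ times. Therefore
$$h(K,\Phi)\gg I\ge2^{-u}V^{J-u}\gg\bigl(d_K^{(1+\eta)/(2g)-(u+1)\kappa}\bigr)^{1-\kappa}.$$
For small $\kappa$ the exponent exceeds $1/(2g)$. This proves the bound in Theorem 3. Its last sentence follows from this bound and Theorem 2. ∎

## 7. All genera at once

Let $K$ be a Weyl CM field. Let $\chi$ be the character of $K/F$, let $\mathfrak f$ be its finite conductor, and let $t$ be the number of primes dividing $\mathfrak f$. In Lemma 11 and the proof of Theorem 4, all constants are absolute.

The first step extends the genus-theory argument of [KS, §3] to all degrees.

**Lemma 11.** $h(K,\Phi)\ge2^{-t-2}\,h_K/h_F$.

*Proof.* Let $\mathcal C$ be the group of pairs $(\mathfrak b,\beta)$, where $\mathfrak b$ is a fractional ideal of $K$ and $\beta\in F$ is a totally positive generator of $\mathfrak b\bar{\mathfrak b}$, modulo the pairs $((x),x\bar x)$. The homomorphism $\mathfrak a\mapsto(\mathfrak n(\mathfrak a),\mathrm N\mathfrak a)$ from $I_{K^r}$ to $\mathcal C$ has kernel $I_0$. So its image $\mathcal G$ has order $h(K,\Phi)$.

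Let $\iota:K\to\widetilde K$ be the inclusion in the Galois closure. For a CM type $\Psi$ and an ideal $\mathfrak A$ of $\widetilde K$, put
$$m_\Psi(\mathfrak A)=\Bigl(\prod_{\sigma\in G:\ \iota\in\sigma\Psi}\sigma\mathfrak A,\ \mathrm N\mathfrak A\Bigr)\in\mathcal C,$$
where the product is extended from $K$ and is regarded as an ideal of $K$. The element $m_\Phi(\mathfrak A)$ is the image of $N_{\widetilde K/K^r}\mathfrak A$, so it lies in $\mathcal G$. All types are conjugate and $m_{\tau\Phi}(\tau\mathfrak A)=m_\Phi(\mathfrak A)$. So every $m_\Psi$ takes values in $\mathcal G$.

Divide the maps attached to two types that differ only at $\iota$ and $\bar\iota$. This shows that $(\mathfrak b/\bar{\mathfrak b},1)\in\mathcal G$ for every ideal $\mathfrak b$ that is a norm from $\widetilde K$ to $K$. The group $\operatorname{Gal}(\widetilde K/K)=\{\pm1\}^{g-1}\rtimes S_{g-1}$ has abelianization of order at most $4$. By class field theory, such norms therefore form a subgroup of index at most $4$ in $\operatorname{Cl}_K$.

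By Hilbert's Theorem 90, every class in the kernel of the map $\operatorname{Cl}_K\to\mathcal C$, $\mathfrak b\mapsto(\mathfrak b/\bar{\mathfrak b},1)$, contains a conjugation-invariant ideal. There are at most $2^th_F$ such classes. The lemma follows. ∎

*Proof of Theorem 4.* We follow the approach of Stark and Odlyzko to class numbers of CM fields. Lemma 11 and the class number formula give
$$\log h(K,\Phi)\ge\tfrac12\log(d_F\mathrm N\mathfrak f)-g\log2\pi-t\log2+\log L(1,\chi)-O(1).\tag{13}$$
By (6) there is an absolute $y\ge4$ such that
$$\log L(1,\chi)\ge-\sum_{\substack{\mathrm N\mathfrak p\le y\\ \mathfrak p\nmid\mathfrak f}}\log\Bigl(1+\frac1{\mathrm N\mathfrak p}\Bigr)-\frac1{200}\log(3d_K).\tag{14}$$

Next we use the unconditional Odlyzko–Poitou inequality [Od, §2]. For $F$ totally real of degree $g$ and $f(x)=e^{-x^2/b}$, it states that
$$\log d_F\ge g\,C(b)-4\int_0^\infty f(x)\,dx+4\sum_{\mathfrak p}\frac{\log\mathrm N\mathfrak p}{1+\mathrm N\mathfrak p}f(\log\mathrm N\mathfrak p).$$
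Here, with $\gamma$ denoting Euler's constant,
$$C(b)=1+\gamma+\log4\pi-\int_0^\infty(1-f(x))\Bigl(\frac1{\sinh x}+\frac1{2\cosh^2(x/2)}\Bigr)dx .$$
As $b\to\infty$ we have $C(b)\to4.108\ldots$. Fix $b$ with $C(b)\ge4.1$ and $f(\log y)\ge0.99$.

We have $0.45\cdot4.1>\log2\pi$. Also, for every integer $q\ge2$,
$$0.45\cdot4\cdot0.99\,\frac{\log q}{1+q}\ge\log\Bigl(1+\frac1q\Bigr).$$
For $q=2$ this reads $0.411\ldots\ge0.405\ldots$, and for $q\ge3$ the left side exceeds $1/q$. Hence
$$0.45\log d_F\ge g\log2\pi+\sum_{\mathrm N\mathfrak p\le y}\log\Bigl(1+\frac1{\mathrm N\mathfrak p}\Bigr)-O(1).\tag{15}$$

For $\mathfrak p\mid\mathfrak f$, let $Q_{\mathfrak p}$ be the norm of the $\mathfrak p$-part of $\mathfrak f$. Ramification above $2$ is wild, so $Q_{\mathfrak p}\ge3$. Put $\epsilon_{\mathfrak p}=1+1/\mathrm N\mathfrak p$ if $\mathrm N\mathfrak p\le y$, and $\epsilon_{\mathfrak p}=1$ otherwise. Then
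$$\epsilon_{\mathfrak p}Q_{\mathfrak p}^{0.45}\ge2,\tag{16}$$
because $\frac43\cdot3^{0.45}$, $\frac54\cdot4^{0.45}$ and $5^{0.45}$ all exceed $2$.

Combine (13)–(16) and use $d_K=d_F^2\mathrm N\mathfrak f$. This gives
$$\log h(K,\Phi)\ge\tfrac1{20}\log(d_F\mathrm N\mathfrak f)-\tfrac1{200}\log d_K-O(1)\ge\tfrac1{50}\log d_K-O(1).\qquad∎$$

*Proof of Corollary 5.* (i) Since $[K^r:\mathbb Q]\le2^g$, Theorem 1(b) gives $\Delta^{1/(2g)}\ll_g h\log\log\Delta$. This implies the stated bound. There are finitely many orders of given rank and bounded discriminant. Each has finitely many lattices up to scaling (Jordan–Zassenhaus). Each abelian variety has finitely many principal polarizations up to isomorphism (Narasimhan–Nori). Torelli's theorem gives the finiteness.

(ii) Let $(A,\lambda)$ be the Jacobian, and let $\sigma$ fix $K^r\,\mathbb Q(A,\lambda)$. An isomorphism $(A,\lambda)\to(A,\lambda)^\sigma$ induces an automorphism of $K$ preserving $\Phi$. This automorphism is trivial because $\Phi$ is primitive, so the isomorphism is $K$-linear.

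By the main theorem of complex multiplication, the ideal of any idele representing $\sigma$ then lies in $I_0$. So $\sigma$ fixes the class field of $I_0$, and $h(K,\Phi)\le h$. Theorem 4 bounds $d_K$, and Minkowski's discriminant bound then bounds $g$. Now apply (i). ∎
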